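\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\phi}{\varphi}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\inn}{\text{ in }}
\newcommand{\Piv}{\mathrm{Piv}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\newcommand{\I}[1]{{\mathds{1}}_{#1}}
\allowdisplaybreaks
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
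\newtheorem{rmk}[theo]{Remark}

\title{Gluing without sprinkling and critical excursion sets of the massive Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a gluing inequality, with no change of level, for the excursion sets of the Gaussian free field on $\Z^d$, $d\ge3$, with an arbitrary positive mass. We deduce a power-law bound on the one-arm probability at the critical level, local H\"older continuity of the percolation function, and a polynomial bound on the correlation length on both sides of the critical level. The massless case remains open.
\\[.2cm]\textbf{Keywords:} percolation, Gaussian free field, critical exponents, relative entropy
\\[.2cm]\textbf{AMS subject classifications:} Primary 60K35, 82B43.
\end{abstract}

\section{Mixing and gluing inequalities}
\label{s_gluing}

Fix $d\ge3$ and $\lambda\in(0,1)$. The massive Gaussian free field (GFF) on $\Z^d$ is the centered Gaussian field $\phi$, with law $\IP$, whose covariance is
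\[
 g(x,y)=\sum_{n\ge0}\lambda^nP_x[X_n=y],
\]
where $X$ is simple random walk. Given all the other values, $\phi_x$ is normal with variance $1$ and mean $\lambda\bar\phi_x$, where $\bar\phi_x$ is the average of $\phi$ over the neighbours of $x$. The excluded value $\lambda=1$ gives the massless field studied by Popov and R\'ath~\cite{PR}.

Given a level $h$, a site $x$ is \emph{open} if $\phi_x\ge h$ and \emph{closed} otherwise. Its \emph{state} is $\sigma_x=\I{\{\phi_x\ge h\}}$. Paths are nearest-neighbour paths, identified with their sets of sites, and are not assumed to be open. We write $S\lr T\inn\Lambda$ if an open path contained in $\Lambda$ joins a site of $S$ to a site of $T$, and omit $\Lambda$ when $\Lambda=\Z^d$. Let $B(x,r)$ and $\partial B(x,r)$ be the $\ell^\infty$-ball and sphere in $\Z^d$. Let $D(x,r)$ be the set of sites at Euclidean distance $\|\cdot\|$ at most $r$ from $x\in\R^d$, and put $\Lambda^{(r)}=\bigcup_{x\in\Lambda}D(x,r)$. Define
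\[
 \pi_h(N)=\IP[0\lr\partial B(0,N)],\quad \theta(h)=\IP[0\lr\infty],\quad h_*=\inf\{h:\theta(h)=0\}.
\]
The critical level $h_*$ is finite, by a Peierls argument; see also \cite{Rod}. We fix an arbitrary $h_0<h_*$ and consider levels in $[h_0,h_*+1]$. Positive constants $c,C,\dots$ depend only on $d$, $\lambda$ and $h_0$.

The decoupling inequalities of \cite{PR} remove dependence at the price of a small change of level, called sprinkling. This price can be paid away from $h_*$, but not at $h_*$ itself. In this section we state inequalities that keep the level fixed. We begin with the standard properties of the field.

\begin{prop}
\label{p_mix}
{\rm(i)} Conditionally on the states of any finite set of sites, $\phi$ is positively associated, and each remaining site is open with probability in $[c_0,1-c_0]$.

{\rm(ii)} If $E_1,E_2$ are nonempty events determined by the states in finite sets $U_1,U_2$ at distance $s\ge2$, then
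\[
 \Big|\log\frac{\IP[E_1\cap E_2]}{\IP[E_1]\,\IP[E_2]}\Big|\le C|U_1|\lambda^{s/2}.
\]
\end{prop}

Mixing does not tell us how to prolong a cluster. Once the cluster has been found, so has its closed boundary, and this boundary lies exactly where we wish to continue. Our main inequality says that a random open path is nevertheless almost as well connected as a deterministic path.

\begin{theo}
\label{t_glue}
There exist $\kappa,\varepsilon_0\in(0,1]$ such that the following holds for $h\in[h_0,h_*+\varepsilon_0]$. Let $\Lambda$ be finite, let $S,A,T\subset\Lambda$, and put
\[
 \eta=\max_\gamma\IP[\gamma\nlr T\inn\Lambda],
\]
where $\gamma$ ranges over the paths in $\Lambda$ that start in $S$ and meet $A$ exactly at their last site. Then, for all $r\ge1$,
\begin{equation}
\label{e_glue}
 \IP[S\lr A\inn\Lambda,\ S\nlr T\inn\Lambda^{(r)}]\le\eta^\kappa+C|\Lambda|e^{-cr}.
\end{equation}
\end{theo}

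Letting $r\to\infty$ removes the error term.

\begin{cor}
\label{c_glue}
In the setting of Theorem~\ref{t_glue}, $\IP[S\lr A\inn\Lambda,\ S\nlr T]\le\eta^\kappa$.
\end{cor}

The only information about the critical level that enters the proof is the following routine bound.

\begin{prop}
\label{p_lower}
We have $\pi_{h_*}(N)\ge cN^{1-d}$ for all $N\ge1$.
\end{prop}

\begin{rmk}
The closest earlier result is due to Feng \cite[Theorem~2]{Feng}, who proved the analogue of Corollary~\ref{c_glue}, with $\kappa=1/3$, for independent bond percolation on finite graphs. It is a path version of the inequality conjectured by Kozma and Nitzan~\cite{KN} and proved in \cite{Leder,OpenAI}; see also the separation inequality of Wu and Yang~\cite{WY}. These arguments use independence, and the extension to the random-cluster model in \cite{JLS} uses that a closed boundary can only hinder the configuration beyond it. For the GFF, the values on closed sites influence the field beyond them in either direction.

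We take from \cite{Feng} the comparison with deterministic paths and the idea of selecting an open path at random. The rest of our proof is different. We condition on the event in \eqref{e_glue}, explore the cluster of $T$, and estimate the relative entropy of this exploration from both sides. Relative entropy of explorations was used for another purpose by Dewan and Muirhead~\cite{DM}.
\end{rmk}

We apply these results in Section~\ref{s_connect} and prove them in Section~\ref{s_proofs}.

\section{Connectivity decay at and near the critical level}
\label{s_connect}

Finiteness of $h_*$ for the massless field was shown in \cite{BLM,RS}. Popov and R\'ath~\cite{PR} proved exponential decay of connectivity (with a logarithmic correction for $d=3$) above a second threshold $h_{**}$, and pointed to the question whether $h_*=h_{**}$. Duminil-Copin, Goswami, Rodriguez and Severo~\cite{DGRS} proved this equality. Threshold estimates for the massive field were obtained by Rodriguez~\cite{Rod}. These results give no upper bound at $h_*$.

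For independent percolation in dimensions $3\le d\le10$, absence of an infinite critical cluster was proved only in 2026 \cite{Leder,OpenAI,WY}. A power-law bound followed in \cite{Feng}, where a similar claim by Demin is also reported. We obtain such a bound for the GFF with any positive mass, together with bounds that are uniform across the transition.

\begin{theo}
\label{t_main}
There exists $a>0$ such that, for all $N\ge1$,
\begin{equation}
\label{e_crit}
 cN^{1-d}\le\pi_{h_*}(N)\le CN^{-a}.
\end{equation}
In particular, $\theta(h_*)=0$. For all $h\in[h_0,h_*+1]$ and $N\ge1$,
\begin{align}
 \IP[0\lr\partial B(0,N),\ 0\nlr\infty]&\le CN^{-a/2},\label{e_unif}\\
 \IP[0\lr\partial B(0,N),\ 0\nlr\infty]&\le C\exp\big\{-c\big(|h-h_*|^{2/a}N\big)^c\big\}.\label{e_xi}
\end{align}
Moreover, for all $h,h'\ge h_0$,
\begin{equation}
\label{e_holder}
 |\theta(h)-\theta(h')|\le C|h-h'|^{a/(a+d)}.
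\end{equation}
\end{theo}

The proof rests on a finite-size criterion. Put $\beta=1/(4\sqrt d)$. An \emph{$R$-arm at $x$} is a path started at $x$ and stopped when it first leaves $D(x,\beta R/4)$. Define
\begin{equation}
\label{e_eta}
 \eta_h(R)=\sup\IP\big[\gamma\nlr D(y,\|x-y\|-\beta R)\inn D(x,dR)\big],
\end{equation}
where the supremum is over $x\in\Z^d$, $R$-arms $\gamma$ at $x$, and $y\in\R^d$ with $\|x-y\|\ge d^2R$. Thus $\eta_h(R)$ is small when every arm is likely to be connected to a point that is closer to any prescribed target. Up to translation, \eqref{e_eta} involves finitely many local events, so $\eta_h(R)$ is continuous in $h$. In the next two lemmas, $h\in[h_0,h_*+\varepsilon_0]$.

\begin{lem}
\label{l_criterion}
There exist $\eta_*>0$ and $R_*$ such that, if $\eta_h(R)<\eta_*$ for some $R\ge R_*$, then $\theta(h)>0$ and, for all $N$,
\[
 \IP[0\lr\partial B(0,N),\ 0\nlr\infty]\le C\exp\{-c(N/R)^c\}.
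\]
\end{lem}

\begin{proof}
We drop $h$ from the notation and take $R$ large. Let $k=\lceil2/\kappa\rceil$, and let $\ell\ge2$ be a large integer depending on $k$ and $d$. We first steer clusters along $k$ disjoint tubes, in the spirit of \cite{GM}, to show that
\begin{equation}
\label{e_rec}
 \eta(\ell R)\le C_1\eta(R)^2+C_1e^{-cR}.
\end{equation}

Put $R'=\ell R$, and take $x,\gamma,y$ as in the definition of $\eta(R')$. Let $u$ be the unit vector pointing from $x$ to $y$. The target ball in \eqref{e_eta} contains $D(x+R'u,R'/2)$. Let $w$ be the vector from $x$ to the last site of $\gamma$. Choose a unit vector $v$ with $\|v-u\|\le1/5$ that makes an angle at least $1/5$ with the line spanned by $w$. If $e$ is the unit vector along the component of $w$ orthogonal to $v$, then $\langle w,e\rangle\ge\beta R'/24$. So, for large $\ell$, the path $\gamma$ contains sites $x_1,\dots,x_k$ whose scalar products with $e$ differ pairwise by at least $10d^2R$. It also contains an $R$-arm $\gamma_i$ at each $x_i$.

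Fix $i$, put $s=2d^2R$ and $J=\lfloor2\ell/\beta\rfloor$, and for $0\le n\le J$ define
\[
 y_n=x_i+(s+\beta R+n\beta R/2)v,\qquad A_n=D(y_n,s).
\]
Let $\Lambda_n$ be the set of sites within distance $3d^2R+nR/J$ of the segment $[x_i,y_J]$. For large $\ell$ we have $A_J\subset D(x+R'u,R'/2)$ and $\Lambda_J\subset D(x,dR')$.

By \eqref{e_eta}, $\IP[\gamma_i\nlr A_0\inn\Lambda_0]\le\eta(R)$. Now let $n<J$, and consider a path from $\gamma_i$ that meets $A_n$ exactly at its last site $x'$. Since $\dist(\gamma_i,A_n)>\beta R/4$, its reversal contains an $R$-arm at $x'$. Also,
\[
 d^2R\le s-1-\beta R/2\le\|x'-y_{n+1}\|\le s+\beta R/2.
\]
Hence this path is connected to $A_{n+1}$ in $\Lambda_n$ with probability at least $1-\eta(R)$. Applying Theorem~\ref{t_glue} for each $n$, with $S=\gamma_i$ and $r=R/J$, we get
\[
 \IP[\gamma_i\nlr A_J\inn\Lambda_J]\le(J+1)\eta(R)^\kappa+Ce^{-cR}.
\]
The $k$ tubes are at mutual distance at least $R$. By Proposition~\ref{p_mix}(ii), the probability that all of them fail is at most twice the product of the individual probabilities. As $k\kappa\ge2$, this proves \eqref{e_rec}.

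Choose $\eta_*$ small and then $R_*$ large. If $R\ge R_*$ and $\eta(R)<\eta_*$, then \eqref{e_rec} gives by induction
\[
 \eta(R_n)\le\eta_*^{(3/2)^n},\qquad R_n=\ell^nR.
\]
Let $t\ge2R_n$ and $S\subset D(0,t-\beta R_n/2)$. A path from $S$ stopped on leaving $D(0,t)$, at a site $x'$, contains an $R_n$-arm at $x'$. We use \eqref{e_eta} with $y=x'+d^2R_nx'/\|x'\|$, and Corollary~\ref{c_glue} with $\Lambda=D(0,t+1+dR_n)$, to obtain
\[
 \IP[S\lr D(0,t)^c,\ S\nlr D(0,t+\beta R_n)^c]\le\eta(R_n)^\kappa.
\]
At most $2\ell/\beta$ such steps lead from $2R_n$ to $2R_{n+1}$. Therefore, for every $S\subset D(0,2R-\beta R/2)$ and $n\ge0$,
\begin{equation}
\label{e_out}
 \IP[S\lr D(0,2R_n)^c,\ S\nlr\infty]\le C\eta_*^{\kappa(3/2)^n},
\end{equation}
where $C$ does not depend on the small number $\eta_*$. The choice $S=\{0\}$ gives the tail bound. For $S=D(0,2R-\beta R/2)$, applying \eqref{e_eta} to an arm inside $S$ at a boundary site of $S$ gives $\IP[S\nlr D(0,2R)^c]\le\eta_*$. By \eqref{e_out}, $\IP[S\nlr\infty]\le\eta_*+C\eta_*^\kappa<1$, so $\theta(h)>0$.
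\end{proof}

The criterion holds at any scale where the one-arm probability is nearly constant. The use of such scales, with a second moment computation along a path, follows \cite[Section~3]{Feng}.

\begin{lem}
\label{l_flat}
There exist $a\in(0,1/4]$ and $R_{**}\ge R_*$ with the following property. If $R\ge R_{**}$ is a power of $2$ and $s^a\pi_h(s)\le R^a\pi_h(R)$ for all powers of two $1\le s\le R$, then $\eta_h(R)<\eta_*$.
\end{lem}

\begin{proof}
Let $\delta$ be a small negative power of $2$, and put $r=\delta R$ and $\varepsilon=\delta^{-a}-1$. The hypothesis gives $\pi(r)-\pi(R)\le\varepsilon\pi(R)$ and $\pi(R)\ge cR^{-1/4}$.

Cover $\partial B(0,R)$ by the $G=d2^d$ sets
\[
 Q=\{w\in\partial B(0,R):s_iw_i=R,\ s_jw_j\ge0\text{ for all }j\},
\]
indexed by $1\le i\le d$ and signs $s_1,\dots,s_d$. The lattice symmetries permute them transitively. Let $v_Q$ be the conditional probability of $\{0\nlr Q\inn B(0,R)\}$ given the states in $B(0,r)$. By conditional positive association,
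\[
 \IE\Big[\I{\{0\lr\partial B(0,r)\}}\prod_Qv_Q\Big]\le\pi(r)-\pi(R)\le\varepsilon\pi(R).
\]
By Markov's inequality and symmetry, for each $Q$ the event
\[
 E_0=\{0\lr\partial B(0,r),\ v_Q\le(2\varepsilon)^{1/G}\}
\]
has probability $p\ge\pi(R)/(2G)$. It is determined by the states in $B(0,r)$. Write $E_z$ for its translate by $z$.

Take $x,\gamma,y$ as in \eqref{e_eta}. Choose $Q$ so that $s_j(y_j-x_j)\ge0$ for all $j$ and $|y_i-x_i|$ is maximal. For $w\in Q$ we have $\langle w,y-x\rangle\ge R\|x-y\|/\sqrt d$ and $\|w\|^2\le dR^2\le R\|x-y\|/\sqrt d$, so that
\[
 \|x+w-y\|\le\|x-y\|-2\beta R.
\]
It therefore suffices to find $z\in\gamma$ for which $F_z=\{z\lr z+Q\inn B(z,R)\}$ occurs.

The path $\gamma$ contains sites $z_1,\dots,z_n$, with $n\ge cR$, such that $\|z_i-z_j\|_\infty\ge|i-j|$. Let $Y$ be the number of $i$ for which $E_{z_i}$ occurs. If $\|z_i-z_j\|_\infty\ge3r$, Proposition~\ref{p_mix}(ii) gives $\IP[E_{z_i}\cap E_{z_j}]\le(1+o(1))p^2$, where $o(1)$ refers to $R\to\infty$ with $\delta$ fixed. Otherwise $m=|i-j|<3r$, and for $m\ge6$ the same proposition gives
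\[
 \IP[E_{z_i}\cap E_{z_j}]\le C\pi(\lfloor m/3\rfloor)^2\le Cp^2(R/m)^{1/2}.
\]
The pairs with $m<6$ contribute at most $11np$ in total, and $np\ge cR^{3/4}$. Hence $\Var Y\le(C\sqrt\delta+o(1))(np)^2$, with $C$ independent of $\delta$ and $a$. The expected number of $i$ for which $E_{z_i}\setminus F_{z_i}$ occurs is at most $(2\varepsilon)^{1/G}np$. Comparing both counts with $np/2$, we find
\[
 \eta_h(R)\le C\sqrt\delta+o(1)+2(2\varepsilon)^{1/G}.
\]
We now choose $\delta$ small, then $a$ small, and finally $R_{**}$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
For $h\in[h_0,h_*]$, let $R(h)\le\infty$ be the least power of two $R\ge R_{**}$ with $\eta_h(R)<\eta_*$. By Lemma~\ref{l_flat}, the sequence $s^a\pi_h(s)$, indexed by powers of two, reaches no new maximum in $[R_{**},R(h))$. Thus
\begin{equation}
\label{e_upto}
 \pi_h(N)\le CN^{-a}\qquad\text{for }1\le N\le R(h).
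\end{equation}
If $R(h_*)$ were finite, the criterion of Lemma~\ref{l_criterion} would hold, by continuity, at some level $h>h_*$. This would give $\theta(h)>0$, which is impossible. So $R(h_*)=\infty$, and \eqref{e_crit} follows from \eqref{e_upto} and Proposition~\ref{p_lower}.

For $h\ge h_*$, the bound \eqref{e_unif} follows by monotonicity. For $h<h_*$, it follows from \eqref{e_upto} at $\lfloor\sqrt N\rfloor$ if $R(h)\ge\sqrt N$, and from Lemma~\ref{l_criterion} otherwise.

The covariance matrix $g_B$ of $\phi$ on $B=B(0,N)$ is at least $1/2$ times the identity. A shift of $\phi$ by $h-h'$ on $B$ therefore changes its law by at most $CN^{d/2}|h-h'|$ in total variation. Together with \eqref{e_unif}, this gives $|\theta(h)-\theta(h')|\le CN^{d/2}|h-h'|+CN^{-a/2}$. Optimizing in $N$ proves \eqref{e_holder}.

It remains to prove \eqref{e_xi}. We claim that, for $h_1\in[h_0,h_*]$ and $N\le R(h_1)$,
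\begin{equation}
\label{e_diff}
 \pi_h(N)\le\exp\{-c(h-h_1)N^a\},\qquad h\in[h_1,h_*+1].
\end{equation}
Let $f=\I{\{0\lr\partial B(0,N)\}}$. We use the OSSS inequality for monotonic measures \cite[Theorem~1.1]{DRT}. It states that $\Var f\le\sum_x\delta_x\Cov(f,\sigma_x)$ for increasing $f$, where $\delta_x$ is the probability that a given decision tree for $f$ reveals $x$. The law of $\sigma$ on $B$ is monotonic by Proposition~\ref{p_mix}(i). Explore the clusters of $\partial B(0,k)$ in $B$, and average over $1\le k\le N$. By \eqref{e_upto}, the averaged $\delta_x$ is at most $CN^{-1}\sum_{n\le N}\pi_h(n)\le CN^{-a}$. Since $1-\pi_h(N)\ge c_0$, we get
\[
 \sum_{x\in B}\Cov(f,\sigma_x)\ge cN^a\pi_h(N).
\]
Next, as in \cite{Rod}, differentiating the Gaussian density gives $-\partial_h\pi_h(N)=\sum_{x\in B}e(x)\Cov(f,\phi_x)$ with $e=g_B^{-1}\mathbf 1$. By the last-exit decomposition, $e(x)$ is the probability that the walk from $x$, killed with probability $1-\lambda$ at each step, never returns to $B$. So $e(x)\ge1-\lambda$.

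Finally, $\IE[\phi_x\mid\sigma_B]-c_0\sigma_x/2$ is increasing in $\sigma_B$. In the coordinates other than $x$, this is conditional positive association. In the coordinate $x$, it holds because the density of $\phi_x$ given $\sigma_x=1$ and the other states is at most $1/c_0$, so that its mean is at least $h+c_0/2$. Hence $\Cov(f,\phi_x)\ge\frac{c_0}2\Cov(f,\sigma_x)$, and integration gives \eqref{e_diff}.

Taking $h_1=h_*$ in \eqref{e_diff} proves \eqref{e_xi} above $h_*$. For $h_1<h_*$, take $h=h_*$ in \eqref{e_diff} and compare with Proposition~\ref{p_lower}. This gives $R(h_1)\le C(h_*-h_1)^{-2/a}$, and Lemma~\ref{l_criterion} completes the proof.
\end{proof}

The question one would most like to answer is whether $\theta(h_*)=0$ for the massless field in every dimension $d\ge3$. We do not answer it. Our constants, including $\kappa$ and $a$, are not uniform as $\lambda\to1$. The essential use of the mass is in Steps~4 and~5 below, where the exponentially small influence of a distant cluster is compared with the subexponential cost of connecting to it. For $\lambda=1$ the influence decays only polynomially, and the comparison fails.

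\section{Proofs of the gluing results}
\label{s_proofs}

A \emph{boundary condition} is a triple $\omega=(V,b,\tau)$. Here $V\subset\Z^d$ is finite, $b$ is a real function on the outer boundary of $V$, and $\tau$ prescribes the states of some sites of $V$. Let $\IP^\omega$ be the law of $\phi$ on $V$ given the boundary values $b$ and the states $\tau$. For a function $f$ on the outer boundary, put $H_f(x)=E_x[\lambda^{\mathfrak t}f(X_{\mathfrak t})]$, where $\mathfrak t$ is the exit time from $V$.

\begin{lem}
\label{l_gauss}
For every boundary condition $\omega=(V,b,\tau)$, the following hold.
\begin{itemize}
\item[\rm(a)] $\IP^\omega$ is positively associated.
\item[\rm(b)] If $\omega'=(V,b',\tau)$, then $\IP^\omega$ and $\IP^{\omega'}$ can be coupled so that $|\phi-\phi'|\le H_{|b-b'|}$.
\item[\rm(c)] $\IE^\omega|\phi_x|\le H_{|b|}(x)+C_0$ for $x\in V$.
\item[\rm(d)] For $F\subset V$ and $t>0$,
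\[
 \IP^\omega\big[|\phi_x-\IE^\omega\phi_x|\ge t\text{ for all }x\in F\big]\le\big(2e^{-(1-\lambda)t^2/2}\big)^{|F|}.
\]
\end{itemize}
\end{lem}

\begin{proof}
The density of $\IP^\omega$ is proportional to $e^{-q}$ on a product of intervals, where $q$ is quadratic. The Hessian of $q$ has nonpositive off-diagonal entries, which gives (a) by the FKG inequality for densities \cite{KR}. It is also at least $1-\lambda$ times the identity. The Brascamp--Lieb variance inequality \cite{BL}, applied to exponential tilts, then yields
\[
 \IE^\omega\exp\langle f,\phi-\IE^\omega\phi\rangle\le\exp\big\{\|f\|^2/(2(1-\lambda))\big\}.
\]
Taking $f=\pm(1-\lambda)t$ on $F$ and summing over the signs gives (d).

Given the other values, $\phi_x$ is normal with mean $m=\lambda\bar\phi_x$ and variance $1$, possibly conditioned on a half-line with endpoint $h$. The quantiles of this law are nondecreasing and $1$-Lipschitz in $m$, and its absolute first moment is at most $|m|+|h|+2$. Run the heat-bath chains for $\omega$ and $\omega'$ from the same configuration, using the same quantiles. Since $H_f=\lambda\bar H_f$ in $V$, each update preserves the inequality in (b), and (b) follows in the limit. Similarly, $u(x)=\IE^\omega|\phi_x|$ satisfies $u\le\lambda\bar u+|h|+2$, and the maximum principle gives (c).
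\end{proof}

Call $x\in V$ \emph{free} for $\omega$ if its state is not prescribed, all its neighbours lie in $V$, and $H_{|b|}\le1$ at these neighbours. With $\Phi$ the standard normal distribution function, (c) gives for free $x$
\begin{equation}
\label{e_energy}
 \IP^\omega[\sigma_x=1]=\IE^\omega\Phi(\lambda\bar\phi_x-h)\in[c_0,1-c_0].
\end{equation}
This remains true when the states of any other sites are prescribed.

Suppose next that $|b|\le M$, where $M\ge1$, and that all sites within graph distance $\delta$ of a set $F$ lie in $V$ and are not prescribed. Then every event $E$ determined by the states in $F$ satisfies
\begin{equation}
\label{e_local}
 |\IP^\omega[E]-\IP[E]|\le CM|F|\lambda^\delta.
\end{equation}
Indeed, condition both measures on the values outside this neighbourhood of $F$ and couple them as in (b). By (c), the bound in (b) has mean at most $CM\lambda^\delta$ on $F$. It remains to note that the conditional density of each $\phi_x$ is at most $1$.

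\begin{lem}
\label{l_ratio}
Let $\omega'=(V',b',\tau')$ be obtained from $\omega=(V,b,\tau)$ by revealing some values and states of sites of $U\subset V$. Assume that $|b|,|b'|\le M$, where $M\ge1$. Let $F$ be a set of sites free for $\omega$, such that the sites of $F\setminus U$ are also free for $\omega'$. Let $\Delta$ be the distance between $F$ and $U$ in the graph induced on $V$. Then, for $\zeta\in\{0,1\}^F$, the ratio $L=\IP^{\omega'}[\sigma_F=\zeta]/\IP^\omega[\sigma_F=\zeta]$ satisfies
\[
 L\le e^{CM|U|},\qquad\text{and}\qquad|\log L|\le CM|U|\lambda^{\Delta/2}\quad\text{if }\Delta\ge2.
\]
\end{lem}

\begin{proof}
Write both probabilities as products of conditional probabilities for single sites. By \eqref{e_energy}, the sites within distance $1$ of $U$ contribute a factor at most $e^{C|U|}$ to $L$.

Let $x\in F$ be at distance $\delta\ge2$ from $U$ in $V$. In each of the two conditional measures that define its factor, condition further on the values in $U$. This gives two boundary conditions on $V\setminus U$ that differ only in their values on $U$. These values have absolute mean at most $M+C_0$, by (c). By (b) and the formula in \eqref{e_energy}, the two conditional probabilities for $x$ differ by at most $CM\lambda^\delta$. Both are at least $c_0$, so their logarithms also differ by at most $CM\lambda^\delta$. There are at most $|U|(2\delta+1)^d$ such sites $x$, and we sum over $\delta\ge\max(\Delta,2)$.
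\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_mix}]
Take $b=0$ and let $V$ increase to $\Z^d$. Part (i) follows from Lemma~\ref{l_gauss}(a) and \eqref{e_energy}. Part (ii) follows from Lemma~\ref{l_ratio} with $U=U_1$ and $F=U_2$, by summing over the states.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_lower}]
Let $p=\IP[B(0,L)\lr\partial B(0,3L)]$ with $L$ large, and tile $\Z^d$ by translates of $B(0,L)$. If $0\lr\infty$, then for every $n$ there is a self-avoiding sequence of $n$ adjacent tiles, starting at $B(0,L)$, at each of which the translated crossing event occurs. At least $n/4^d$ of these events depend on boxes at mutual distance at least $L$. By Proposition~\ref{p_mix}(ii), $\theta(h)\le(2d)^n(2p)^{n/4^d}$ when $p\le1/2$. So $\theta(h)=0$ whenever $p<c$. Since $p$ is continuous in $h$, we must have $p\ge c$ at $h_*$. Finally, $p\le|\partial B(0,L)|\,\pi_h(2L)$.
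\end{proof}

We now prepare the exploration. It will reveal real values only deep inside the region where states are already known. The revealed values then screen what lies behind them, while \eqref{e_energy} continues to hold at the sites whose states are unknown.

Let $j$ be a large integer, and put
\[
 W=100j,\qquad M=\lambda^{-j},\qquad I_z=B(Wz,60j),\qquad O_z=B(Wz,80j).
\]
We call $z\in\Z^d$ an \emph{index}. Indices $z,z'$ are adjacent if $\|z-z'\|_\infty=1$. If $z\ne z'$ are not adjacent, then $O_z$ and $O_{z'}$ are at distance at least $40j$. Until $j$ is fixed, $c$ and $C$ do not depend on $j$, whereas $K$ denotes constants that may.

For a finite set $Z$ of indices, put $I(Z)=\bigcup_{z\in Z}I_z$ and $O(Z)=\bigcup_{z\in Z}O_z$. To \emph{expose} $Z$ is to reveal the values of $\phi$ outside $O(Z)$ and the states outside $I(Z)$. This produces a boundary condition on $O(Z)$. A site is \emph{large} if $|\phi|>M$ there, and the boundary condition is \emph{good} if no site on the outer boundary of $O(Z)$ is large. In that case all sites of $I(Z)$ are free. To \emph{clean} $Z$ is to repeat the following until the boundary condition is good: remove from $Z$ the first index $z$ for which $O_z$ is adjacent to a large site of the outer boundary of $O(Z)$, and expose the new set.

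Let $N(z,k)$ be the event that $z$ belongs to a connected set of $k$ indices in which every index $z'$, with at most one exception, has a large site adjacent to $O_{z'}$. For large $j$ and all $k\ge2$,
\begin{equation}
\label{e_large}
 N(z,k)\text{ has probability at most }e^{-cM^2k}.
\end{equation}
This holds under $\IP$, and under $\IP^\omega$ for good $\omega$ if only sites of the domain are counted. Indeed, there are at most $C^k$ connected sets. In each we can select at least $(k-1)/3^d$ of the relevant indices at mutual distance at least $3$, and one large site for each, in at most $(CW^d)^k$ ways. The selected sites are distinct, and their means are at most $\lambda M+C_0$ in absolute value. So Lemma~\ref{l_gauss}(d) gives \eqref{e_large}.

Theorem~\ref{t_glue} will follow from its conditional version.

\begin{prop}
\label{p_cond}
If $j$ is large, there exist $K\ge1$ and $\varepsilon_0\in(0,1]$ such that the following holds for $h\in[h_0,h_*+\varepsilon_0]$. If $\omega$ is a good boundary condition with index set $Z_0$, and $S,A,T\subset\Lambda\subset I(Z_0)$, then
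\[
 \IP^\omega[S\lr A\inn\Lambda,\ S\nlr T\inn I(Z_0)]\le\max_\gamma\IP^\omega[\gamma\nlr T\inn I(Z_0)]^{1/K},
\]
where $\gamma$ ranges over the same paths as in Theorem~\ref{t_glue}.
\end{prop}

\begin{proof}
Let $\cE$ be the event on the left, which we may assume to have positive probability. Connections are in $I(Z_0)$ unless stated otherwise. Let $\cC$ be the union of the open clusters meeting $S$. Let $\bar\cC$ consist of $\cC$, $S$ and the neighbours of $\cC$ in $I(Z_0)$. Conditioning on the value of $\cC$ amounts to prescribing the states on $\bar\cC$.

\medskip\noindent\emph{Step 1: a random open path.}
Write $S=\{s_1,\dots,s_n\}$. Add to the graph $\Lambda$ auxiliary vertices $r_1,\dots,r_n$, which are always open, and edges $r_ir_{i+1}$ and $r_is_i$. All degrees are at most $2d+1$. Give each vertex $v$ an independent uniform ordering $\xi_v$ of its neighbours. Write $P$ for the joint law of $\phi\sim\IP^\omega$ and $\xi$, and put $\IQ=P[\,\cdot\mid\cE]$.

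Run a depth-first search from $r_1$. At the current vertex, examine its first unexamined neighbour and move there if it is open; step back when no unexamined neighbour remains. Stop on reaching an open site of $A$. Let $\Gamma=(v_0,\dots,v_m)$ be the stack at that time, and let $\cX$ be the set of examined vertices. The part of $\Gamma$ after its last auxiliary vertex is a path $\gamma(\Gamma)$ of the kind in the statement. We claim that, for every site $u$,
\begin{equation}
\label{e_unseen}
 \IQ[u\notin\cX\mid\phi,\Gamma]\ge(2d+1)^{-(4d+2)}\qquad\text{on }\{u\notin\Gamma\}.
\end{equation}

Call a neighbour of $v_i$ an \emph{exit} if it is joined to $A$ by an open path avoiding $v_0,\dots,v_i$. The search produces $\Gamma$ exactly when, for each $i<m$, the vertex $v_{i+1}$ is the first exit in the order $\xi_{v_i}$. Given $\phi$ and $\Gamma$, these orders are therefore independent, and $v_{i+1}$ is the very first vertex of $\xi_{v_i}$ with probability at least $1/(2d+1)$.

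Before moving for good from $v_i$ to $v_{i+1}$, the search examines only neighbours of $v_i$, and some components of the open graph minus $\Gamma$ together with their neighbours. Each such component has $v_i$ as its last neighbour on $\Gamma$, since otherwise it would provide an exit. The site $u$ has at most $2d+1$ neighbours on $\Gamma$, and lies in or next to at most $2d+1$ components. So there are at most $4d+2$ values of $i$ at which $u$ can be examined, and they are determined by $\phi$ and $\Gamma$. If $v_{i+1}$ comes first in $\xi_{v_i}$ for all these $i$, then $u\notin\cX$. This proves \eqref{e_unseen}.

\medskip\noindent\emph{Step 2: exploring from $T$.}
We define decreasing sets $Z_t$ with good boundary conditions, without using $\xi$. A \emph{tip} at time $t$ is a site of $I(Z_t)$ that belongs to $T$, or is adjacent to a site joined to $T$ by an open path in $I(Z_0)\setminus I(Z_t)$. If there is no tip, the exploration ends, and the open cluster of $T$ is known. Otherwise take the first tip $y_t$ and the first $z_t\in Z_t$ with $y_t\in I_{z_t}$. Remove $z_t$, expose and clean, and call the result $Z_{t+1}$. There are at most $|Z_0|$ steps, and sums over $t$ run over the steps performed.

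Let $\cF_t$ be the information revealed before step $t$, and put $\cH_t=\cF_t\vee\sigma(\Gamma)$. Let
\[
 Y_t=I(Z_t)\setminus I(Z_t\setminus\{z_t\})
\]
be the set of sites whose states are revealed in step $t$ before the cleaning. It is $\cF_t$-measurable, and the sets $Y_t$ are disjoint. Let $\Piv(u)$ be the event that $S\nlr T$, but opening $u$ would connect $S$ to $T$. Define
\[
 e(u)=\sum_t\IE_\IQ\big[\I{\{u\in Y_t\}}\IQ[\Piv(u)\mid\cH_t]^2\big].
\]
We shall prove that
\begin{equation}
\label{e_two}
 -\log\max_\gamma P[\gamma\nlr T]\le K\sum_ue(u)\quad\text{and}\quad\sum_ue(u)\le-K\log P[\cE].
\end{equation}
These two inequalities imply the proposition.

\medskip\noindent\emph{Step 3: the second inequality in \eqref{e_two}.}
Let $\cG$ be generated by $\xi$, $\cX$ and the states on $\cX$. Under $P_t=P[\,\cdot\mid\cG\vee\cF_t]$, the field has the boundary condition of time $t$, with the states on $\cX$ prescribed in addition. Since $\cG$ certifies that $S\lr A\inn\Lambda$, we have $\IQ_t:=\IQ[\,\cdot\mid\cG\vee\cF_t]=P_t[\,\cdot\mid S\nlr T]$.

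Let $u\in Y_t\setminus\cX$. The event $E_u=\{S\nlr T\}\setminus\Piv(u)$ is decreasing, as it says that $S\nlr T$ after $u$ is opened. By positive association,
\[
 \IQ_t[\sigma_u=1]=\frac{P_t[\sigma_u=1,\ E_u]}{P_t[S\nlr T]}\le P_t[\sigma_u=1]\big(1-\IQ_t[\Piv(u)]\big).
\]
By \eqref{e_energy} and Pinsker's inequality, the relative entropy of $\IQ_t$ with respect to $P_t$, on the outcome of step $t$, is at least $2c_0^2\IQ_t[\Piv(u)]^2$. We average this bound over $u\in Y_t$, using $|Y_t|\le(2W)^d$. The total relative entropy of $\IQ$ with respect to $P$ is $-\log P[\cE]$, so the chain rule gives
\[
 -K\log P[\cE]\ge\sum_t\sum_u\IE_\IQ\big[\I{\{u\in Y_t\}}\IQ_t[\Piv(u),\ u\notin\cX]^2\big].
\]
By Jensen's inequality we may replace $\IQ_t$ by $\IQ[\,\cdot\mid\cH_t]$. On $\Piv(u)$ the site $u$ is closed, so $u\notin\Gamma$. Thus \eqref{e_unseen} removes the condition $u\notin\cX$ at the cost of a constant factor. This proves the second inequality.

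\medskip\noindent\emph{Step 4: the influence of $\cC$ on one step.}
Both $\I{\cE}$ and the conditional law of $\Gamma$ given $\phi$ are functions of $\cC$. Hence the law of $\phi$ under $\IQ[\,\cdot\mid\cH_t,\cC]$ is $P[\,\cdot\mid\cF_t,\cC]$. Fix a possible value of $\cC$, and let
\[
 L=\frac{P[\cC\mid\cF_{t+1}]}{P[\cC\mid\cF_t]}
\]
be the density of this law on $\cF_{t+1}$ with respect to $P[\,\cdot\mid\cF_t]$. Let $\rho_t\le\infty$ be the least length of a path of indices in $Z_t$ from $z_t$ to an index $z$ with $I_z\cap\bar\cC\ne\emptyset$. We claim that
\begin{equation}
\label{e_chi}
 \IE_P[(L-1)^2\mid\cF_t]^{1/2}\le K\lambda^{7j\rho_t}.
\end{equation}

Let $k$ be the number of indices removed in step $t$, and let $U$ be the union of their boxes $O_z$. A large site that causes a removal lies in $O(Z_t)$, since the boundary condition at time $t$ is good. It therefore lies in $O_z$ for an index $z$ removed earlier in this step. So the removed indices form a connected set containing $z_t$, and $N(z_t,k)$ occurs.

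We apply Lemma~\ref{l_ratio} with $F=\bar\cC\cap I(Z_t)$. A lattice path of length $\Delta$ in $O(Z_t)$ gives a path of at most $\Delta/(39j)+1$ steps in $Z_t$. Hence $\Delta\ge39j(\rho_t-k)$. In particular, $L=1$ if $\rho_t=\infty$. If $k\le\rho_t/2<\infty$, then for large $j$
\[
 |\log L|\le CM\rho_tW^d\lambda^{9j\rho_t}\le\lambda^{7j\rho_t}.
\]
For all $k$ we have $(L-1)^2\le e^{CMW^dk}$. Since $M$ is much larger than $W^d$, \eqref{e_large} shows that the values $k>\rho_t/2$ contribute at most $K\lambda^{14j\rho_t}$ to the second moment. This proves \eqref{e_chi}.

Let $\mathrm{Ent}_t$ be the relative entropy of $\IQ[\,\cdot\mid\cH_t]$ with respect to $P[\,\cdot\mid\cF_t]$ on $\cF_{t+1}$. The corresponding density is the average of $L$ over $\cC$ under $\IQ[\,\cdot\mid\cH_t]$. Relative entropy is at most the $\chi^2$-divergence, so Minkowski's inequality gives
\begin{equation}
\label{e_ent}
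 \mathrm{Ent}_t\le K\Big(\sum_{\rho\ge0}\lambda^{7j\rho}\,\IQ[\rho_t=\rho\mid\cH_t]\Big)^2.
\end{equation}

\medskip\noindent\emph{Step 5: creating a pivotal site.}
Let $\Piv^*(u)=\Piv(u)\cap\{u\in Y_s\text{ for some }s\}$. We claim that if $\rho_t=\rho<\infty$, then there is a site $u\in I(Z_t)\cap B(Wz_t,(\rho+1)W)$, determined by $\cF_t$ and $\cC$, such that
\begin{equation}
\label{e_corr}
 \IQ[\Piv^*(u)\mid\cH_t,\cC]\ge K^{-1}\lambda^{j\rho}.
\end{equation}

We first choose $\varepsilon_0$. By symmetry, some site $x$ with $x_1=j$ is connected to $0$ in $B(0,j)$ with probability at least $\pi_h(j)/(2d(2j+1)^{d-1})$. Reflection in $\{x_1=j\}$, positive association and Proposition~\ref{p_lower} show that, at level $h_*$ and for large $j$,
\[
 \IP[0\lr2je_1\inn B(0,3j)]\ge3j^{-4d}.
\]
Choose $\varepsilon_0$ so that this probability is at least $2j^{-4d}$ for all $h\le h_*+\varepsilon_0$.

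Let $z_t=z^0,\dots,z^\rho$ be a path of indices realizing $\rho_t$. The boxes $I_{z^i}$ with $i<\rho$ contain no site whose state is prescribed by $\cF_t$ or $\cC$. For $1\le i<\rho$, join $Wz^{i-1}$ to $Wz^i$ by a staircase of at most $50d$ axis-parallel steps of length $2j$, staying within $\ell^\infty$-distance $2j$ of the straight segment. Each vertex $v$ of the staircase is within $\ell^\infty$-distance $52j$ of one of the two centers. So \eqref{e_local} applies to $F=B(v,3j)$ with $\delta=5j$. Its error is at most $Cj^d\lambda^{4j}$. Thus each step of the staircase is joined by an open path in $B(v,3j)$ with conditional probability at least $j^{-4d}$.

If $\rho\ge1$, take also a shortest lattice path from $y_t$ to $Wz^0$ in $I_{z^0}$, and a shortest lattice path from $Wz^{\rho-1}$ to $\bar\cC$ in $I_{z^{\rho-1}}\cup I_{z^\rho}$. If $\rho=0$, take instead a shortest lattice path from $y_t$ to $\bar\cC$ in $I_{z_t}$. Let $u$ be the endpoint in $\bar\cC$. It is not in $\cC$: either its predecessor lies outside $\bar\cC$, or $u=y_t$, and then $u\in\cC$ would imply $S\lr T$.

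By positive association and \eqref{e_energy}, with conditional probability at least
\[
 c_0^{CW}j^{-200d^2\rho}\ge K^{-1}\lambda^{j\rho},
\]
all the staircase connections occur and these lattice paths are open except at $u$. Then $u$ belongs to $T$ or is adjacent to its cluster, and $\Piv(u)$ occurs.

Given also all the states in $I(Z_t)$, Lemma~\ref{l_gauss}(c),(d) show that, with probability at least $1/2$, no site of $O(Z_t)\cap B(u,2W)$ is large. In that case no index $z$ with $u\in I_z$ is removed by a later cleaning. But the state of $u$ must be revealed before the exploration ends, since otherwise $u$ would be a tip. So $u\in Y_s$ for some $s\ge t$, which proves \eqref{e_corr}.

\medskip\noindent\emph{Step 6: the first inequality in \eqref{e_two}.}
Put $w(x)=\sum_{\rho\ge0}\lambda^{6j\rho}\I{\{\|x\|_\infty\le(\rho+1)W\}}$, a summable function on $\Z^d$. By \eqref{e_ent}, \eqref{e_corr} and the Cauchy--Schwarz inequality,
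\begin{equation}
\label{e_ent2}
 \mathrm{Ent}_t\le K\sum_{u\in I(Z_t)}w(u-Wz_t)\,\IQ[\Piv^*(u)\mid\cH_t]^2.
\end{equation}
Each index $z$ equals $z_t$ for at most one $t$. Call this stopping time $t(z)$, with $t(z)=\infty$ if there is none. On $\{t(z)<\infty,\ u\in I(Z_{t(z)})\}$, we have
\[
 \IQ[\Piv^*(u)\mid\cH_{t(z)}]=\IE_\IQ\Big[\sum_{s\ge t(z)}\I{\{u\in Y_s\}}\IQ[\Piv(u)\mid\cH_s]\Bigm|\cH_{t(z)}\Big].
\]
At most one term of the sum is nonzero. By Jensen's inequality, the square of the left side, restricted to this event, has mean at most $e(u)$. Summing \eqref{e_ent2} therefore gives
\[
 \IE_\IQ\sum_t\mathrm{Ent}_t\le K\sum_ue(u)\sum_zw(u-Wz)\le K\sum_ue(u).
\]

By the chain rule, the left side is the average over $\Gamma$ of the relative entropy of the whole exploration under $\IQ[\,\cdot\mid\Gamma]$ with respect to its law under $P$. For a fixed path $\gamma$, the event $\{\gamma\nlr T\}$ is determined by the exploration. If $\gamma=\gamma(\Gamma)$, it has probability one under $\IQ[\,\cdot\mid\Gamma]$, because $\gamma\subset\cC$. The relative entropy is then at least $-\log P[\gamma\nlr T]$. This proves the first inequality in \eqref{e_two}, and the proposition.
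\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_glue}]
Fix $j$, $K$ and $\varepsilon_0$ as in Proposition~\ref{p_cond}, and put $\kappa=1/K$. By enlarging $C$, we may assume that $r$ is large. Expose $Z=\{z:O_z\subset\Lambda^{(r)}\}$ and clean it. This gives a good boundary condition $\omega$ with index set $Z_0$.

Each removed index is adjacent to an index removed earlier, or to an index outside $Z$. If an index $z$ with $\dist(Wz,\Lambda)\le r/2$ is removed, then tracing back the removals shows that $N(z,k)$ occurs with $k=\lceil cr\rceil$. By \eqref{e_large}, the probability that this happens for some such $z$ is at most $C|\Lambda|e^{-cr}$.

Otherwise $\Lambda^{(r/4)}\subset I(Z_0)\subset\Lambda^{(r)}$, and \eqref{e_local} gives, for every admissible $\gamma$,
\[
 \IP^\omega[\gamma\nlr T\inn I(Z_0)]\le\IP^\omega[\gamma\nlr T\inn\Lambda]\le\eta+C|\Lambda|e^{-cr}.
\]
By Proposition~\ref{p_cond}, the conditional probability of the event in \eqref{e_glue} is at most $(\eta+C|\Lambda|e^{-cr})^\kappa\le\eta^\kappa+C|\Lambda|e^{-c\kappa r}$. Averaging over $\omega$ completes the proof.
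\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{BLM} J.~Bricmont, J.~L. Lebowitz and C.~Maes, Percolation in strongly correlated systems: the massless Gaussian field, \emph{J. Stat. Phys.} 48 (1987), 1249--1268.

\bibitem{DM} V.~Dewan and S.~Muirhead, Upper bounds on the one-arm exponent for dependent percolation models, \emph{Probab. Theory Related Fields} 185 (2023), 41--88.

\bibitem{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F. Rodriguez and F.~Severo, Equality of critical parameters for percolation of Gaussian free field level sets, \emph{Duke Math. J.} 172 (2023), 839--913.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion, Sharp phase transition for random-cluster and Potts models via decision trees, \emph{Ann. of Math.} 189 (2019), 75--99.

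\bibitem{Feng} Y.~Feng, Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher, arXiv:2612.24674.

\bibitem{GM} G.~R. Grimmett and J.~M. Marstrand, The supercritical phase of percolation is well behaved, \emph{Proc. Roy. Soc. London Ser. A} 430 (1990), 439--457.

\bibitem{JLS} J.~Jiang, S.~Lang and Y.~Sun, A connection inequality for the random-cluster model, arXiv:2610.26419.

\bibitem{KR} S.~Karlin and Y.~Rinott, Classes of orderings of measures and related correlation inequalities. I, \emph{J. Multivariate Anal.} 10 (1980), 467--498.

\bibitem{KN} G.~Kozma and S.~Nitzan, A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality, arXiv:2401.12397.

\bibitem{Leder} J.~Leder, $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in all dimensions $d\ge2$, Lean~4 formalization, Anthropic, 2026.

\bibitem{OpenAI} OpenAI, Critical bond and site percolation on the cubic lattice, preprint, 2026.

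\bibitem{PR} S.~Popov and B.~R\'ath, On decoupling inequalities and percolation of excursion sets of the Gaussian free field, \emph{J. Stat. Phys.} 159 (2015), 312--320.

\bibitem{Rod} P.-F. Rodriguez, A 0--1 law for the massive Gaussian free field, \emph{Probab. Theory Related Fields} 169 (2017), 901--930.

\bibitem{RS} P.-F. Rodriguez and A.-S. Sznitman, Phase transition and level-set percolation for the Gaussian free field, \emph{Comm. Math. Phys.} 320 (2013), 571--601.

\bibitem{WY} W.~Wu and S.~Yang, A new proof for $\theta(p_c)=0$, arXiv:2612.32129.

\end{thebibliography}
\end{document}
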